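# Estimating Maximum Matching in Sublinear Time: Adjacency Lists and Dynamic Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper shows that the size $\nu$ of a maximum matching can be estimated within a factor $1\pm\varepsilon$, from adjacency lists, in time $\tilde O((n+m)/(1+\nu)^{c})$. Here $n$ and $m$ count vertices and edges, and $c>0$ depends only on $\varepsilon$. The bound is $\tilde O(n^{2-c})$ on every graph, and it is polynomially smaller than the input whenever $m\ge n^{1+\Omega(1)}$. To our knowledge, the best ratio previously obtained from adjacency lists in time $n^{2-\Omega(1)}$ was $2/3-\varepsilon$, or slightly above $2/3$ for bipartite graphs. A known lower bound shows that $c$ must tend to zero with $\varepsilon$.

The method comes from backlog-based scheduling in wireless networks. Each vertex carries a price that follows its own measured load, so a price can be evaluated on demand. The paper treats two problems. The first is static estimation, including edge weights in $[0,1]$ with an additive error. The second is maintaining the estimate under edge insertions and deletions, for which the amortized update time is $\tilde O(\rho^{1-c})$ on graphs of arboricity $\rho$.

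## 1 Introduction

How much of a graph must be read to estimate its matching number? The question has been studied for two decades in sublinear algorithms (cf. [21, 20, 3]), and it has applications to dynamic graphs (cf. [10]) and optimal transport (cf. [8]).

In historical order, the main developments are algorithms for bounded degree, constant-factor algorithms for all graphs, additive approximation from the adjacency matrix, and nearly quadratic lower bounds.

Parnas and Ron [21] obtained estimates by simulating distributed algorithms around sampled vertices. Nguyen and Onak [20] achieved error $\varepsilon n$ in time depending only on $\varepsilon$ and the maximum degree $\Delta$. Yoshida, Yamamoto and Ito [25] reduced the dependence on the degree to $\Delta^{O(1/\varepsilon^2)}$. Cohen and Roghani [11] recently obtained $\Delta^{O(1/\varepsilon)}$ for bipartite graphs. These bounds exceed the input size once the degree is a small power of $n$.

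For arbitrary degrees, Behnezhad [3] achieved ratio $1/2-\varepsilon$ in time $\tilde O(n)$. Behnezhad, Roghani, Rubinstein and Saberi [7] passed $1/2$. Mahabadi, Roghani and Tarnawski [19] reached $0.51$ in time $\tilde O(n^{3/2})$. Ratio $2/3-\varepsilon$ in time $n^{2-\Omega_\varepsilon(1)}$ is due to Behnezhad, Roghani and Rubinstein [5] and to Bhattacharya, Kiss and Saranurak [9]. The first of these papers also goes slightly beyond $2/3$ on bipartite graphs.

The closest earlier work is that of Bhattacharya, Kiss and Saranurak [10]. With access to the *adjacency matrix*, they achieve *additive* error $\varepsilon n$ in time $n^{2-\Omega_\varepsilon(1)}$. Beretta and Rubinstein [8] extended this to transport costs. In the dynamic setting, [10] maintains a $1\pm\varepsilon$ estimate with update time $m^{1/2-\Omega_\varepsilon(1)}$. This improves on the $O_\varepsilon(\sqrt m)$ bound of Gupta and Peng [15], who maintain the matching itself. For arboricity $\rho$, Peleg and Solomon [22] maintain the matching with update time $O_\varepsilon(\rho)$.

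On the negative side, Behnezhad, Roghani and Rubinstein [6] proved that for every $\gamma>0$ there is an $\varepsilon>0$ for which error $\varepsilon n$ requires $\Omega(n^{2-\gamma})$ adjacency-list queries. The same was later shown for the matrix [2]. In the list model, this leaves the question of whether ratio $1-\varepsilon$ is possible with any polynomial saving. The gap is clearest at intermediate densities. When degrees are about $\sqrt n$ and $\varepsilon$ is small, none of the results above gives ratio $1-\varepsilon$ faster than reading every list, even with both kinds of query.

The key idea used here is taken from the random access algorithms of Jiang and Walrand [17] and of Jiang, Shah, Shin and Walrand [16]. There, the global computation of an optimal schedule is replaced by one parameter per node. The parameter is held fixed during an epoch. It is then moved by the difference between arrivals and service measured at that node, so it behaves like a scaled backlog. The measurements may be noisy and the schedule of each epoch may be suboptimal, yet the time average is nearly feasible and nearly optimal. Our price update and its drift analysis follow Section 6.2 of [16]. Because the update is local, one price can be computed without computing the others.

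The technical difficulty is to produce a good schedule when almost all prices are unknown. A vertex may have many neighbors, and evaluating all their prices is too expensive. We let every vertex measure, from a small sample of vertices with known prices, the load that it *would* receive at each possible price. A vertex whose load becomes large is served by a fractional matching with tiny entries. For almost every other vertex, the hypothetical measurements rule out all but a few neighbors. A bounded-degree algorithm handles those vertices. The combined schedule may overload a vertex by a constant factor, and the backlog absorbs the excess.

Several other ingredients are borrowed. Stacking implicit solutions of polynomially increasing cost is the plan of [10]. Raising edge rates until a sampled load saturates is used in [14], and sampled peeling in [18]. Allowing bounded overload in each iteration is standard for packing problems [23, 1]. Satisfying odd-set constraints by adding tiny entries to a genuine matching is familiar from stochastic matching [4]. Lemma 4 is a weighted version of the local augmentation method of [20, 25]. The contribution of this paper is their combination with measurements at hypothetical prices. This makes the errors proportional to $\nu$ and the cost a polynomially small fraction of $n+m$.

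Section 2 fixes the model, and Section 3 gives the algorithms and theorems. Section 4 collects known tools and builds the bounded-degree oracle. Section 5 proves the accuracy and running time of the static algorithms. Section 6 treats dynamic graphs, and Section 7 concludes.

## 2 Model and Problem Statement

Let $G=(V,E)$ be a simple graph with $V=\{1,\dots,n\}$, $n\ge2$, and $m$ edges. Edges have weights $w_e\in[0,1]$, all equal to 1 in the unweighted case. Write $\nu$ for the maximum size of a matching and $\nu_w$ for the maximum weight.

The algorithm knows $n$. In unit time it may ask for the degree of a vertex, or for the $i$th entry of its adjacency list together with the weight of that edge. The lists are in arbitrary order. Computation is on a word RAM with random bits.

The notation $\tilde O$ hides a factor depending on $\varepsilon$ and a fixed power of $\log n$. *With high probability* means with probability at least $1-n^{-b}$, for any constant $b$ chosen in advance.

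For $x\in\mathbb R_+^E$, put $|x|=\sum_e x_e$, and call $x(v)=\sum_{e\ni v}x_e$ the *load* of $v$. The indicator vector of a matching $M$ is $\mathbf 1_M$. The endpoints of a maximum matching form a vertex cover of size $2\nu$, so $m\le 2n\nu$.

**Estimation Problem.** Given $\varepsilon\in(0,1)$, output $\hat\nu$ with $|\hat\nu-\nu|\le\varepsilon\nu$. We first solve an additive version. In it, a number $N\in[1,n]$ with $N\ge\nu$ is given, and $\nu_w$ is to be estimated within $\varepsilon N$.

**Dynamic Problem.** An unweighted graph starts empty and undergoes polynomially many edge insertions and deletions. Its arboricity, the least number of forests that cover its edges, never exceeds a known $\rho\ge1$. After every update, an estimate within $\varepsilon\nu$ of the current $\nu$ is required. Updates may depend on earlier outputs.

## 3 Main Results

### 3.1 Estimation Algorithm

**Estimation Algorithm 1.** This algorithm solves the additive version. Set
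$$k=\lceil 100/\varepsilon\rceil,\qquad \delta=1/k,\qquad \alpha=\delta^2,\qquad J=k^3,\qquad L=\lceil\log_2 n\rceil .$$
Let $\kappa=O(k^5)$ be the integer in Lemma 4 below, and set
$$A=5\kappa+7,\qquad c=\frac1{12A^J},\qquad B=\lfloor N^c\rfloor .$$
Fix a large constant $C_1\ge1$. If $B<C_1k^8\log_2^3 n$, read the whole graph and run the $O_\varepsilon(n+m)$-time $(1-\varepsilon)$-approximation of Duan and Pettie [12]. From now on assume
$$B\ge C_1k^8\log_2^3 n. \tag{1}$$
For $0\le j\le J$, define
$$K_j=B^{A^j},\qquad p_j=K_j^{-3},\qquad \tau_j=p_j/B,\qquad D_j=B/\tau_j .$$
These will be an evaluation cost, a sampling rate, a top edge rate and a degree bound. They satisfy $D_j\le K_j^5$, $p_J\ge N^{-1/4}$ and $N\ge B^{12}$. A *$p$-sample* is a fresh random set containing each vertex independently with probability $p$.

*Preprocessing.* Take a $(1/B)$-sample, and let $\Delta$ be the $\lceil\delta N/(2B)\rceil$th largest degree in it, or $0$ if the sample is too small. Treat all vertices of degree above $\Delta$ as isolated. Round weights down to multiples of $\delta$. Both changes are applied to a list when it is read.

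*Prices.* There are $J$ epochs, numbered $0,\dots,J-1$. In epoch $j$, vertex $v$ has a price $r_v(j)\ge0$, starting from $r_v(0)=0$. The *level* of $v$ and the *gain* of an edge $uv$ in this epoch are
$$a_v=\min\{k,\lceil k\,r_v(j)\rceil\},\qquad g_{uv}=w_{uv}-\delta(a_u+a_v).$$
An edge is *profitable* if its gain is positive. Its gain is then at least $\delta$.

A *copy* is a pair $(v,a)$ with $v\in V$ and $a\in\{0,\dots,k\}$. Copies $(u,a)$ and $(v,b)$ are *adjacent* if $uv\in E$ and $w_{uv}>\delta(a+b)$. The copy $(v,a_v)$ is the *true copy* of $v$. Thus two true copies are adjacent exactly when their vertices span a profitable edge.

Epoch $j$ has three steps.

*Step 1: measuring loads.* Every copy $i$ has a counter $\hat\ell(i)$, initially zero, and is initially *open*. Run rounds $t=0,\dots,L$ with rates $\theta_t=\tau_j2^{t-L}$. In round $t$:

- Take a $p_j$-sample and evaluate the levels of its members.
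- For each sampled $u$ whose true copy is open, scan the list of $u$. Add $\theta_t/p_j$ to the counter of every open copy adjacent to $(u,a_u)$.
- At the end of the round, close every copy whose counter is at least 1.

Nonzero counters and closing rounds are kept in a dictionary for the rest of the run. Once Step 1 is over, call a vertex open or closed according to its true copy.

*Step 2: matching the remainder.* For an open vertex $v$, let
$$\Gamma_j(v)=\{u:\ \text{some open copy of }u\text{ is adjacent to }(v,a_v)\}.$$
For a closed vertex, let $\Gamma_j(v)=\emptyset$. Computing this set requires the level of $v$ but no other level.

Call $v$ *usable* if it is open and $|\Gamma_j(v)|\le D_j$. Let $H_j$ consist of the profitable edges with two usable ends. If $uv\in H_j$ then $u\in\Gamma_j(v)$, so $H_j$ has maximum degree at most $D_j$. Let $M_j$ be the matching given by Lemma 4 for $H_j$ and the gains $g$, with a fresh random seed.

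*Step 3: updating prices.* Put
$$\hat x_v=\mathbf 1_{M_j}(v)+3k\,\hat\ell(v,a_v),\qquad r_v(j+1)=\big[r_v(j)+\alpha(\hat x_v-1-3\delta)\big]_+ . \tag{2}$$
So $r_v/\alpha$ is the backlog of a queue that receives the measured load and is served at rate $1+3\delta$.

Only Step 1 is carried out explicitly. Steps 2 and 3 are definitions, evaluated recursively at a vertex when a later epoch needs its level. Section 5.2 gives the procedure.

*Output.* For a profitable edge $e$ of epoch $j$, let $y^j_e$ be the sum of $\theta_t$ over the rounds during which the true copies of both its ends were open. For other edges, let $y^j_e=0$. The *schedule* of epoch $j$ and the average schedule are
$$x^j=\mathbf 1_{M_j}+3k\,y^j,\qquad \bar x=\frac1J\sum_{j<J}x^j .$$
Take a $p_J$-sample $R$. Evaluate the levels and matching partners of its members in all epochs, and scan their lists. This determines $\bar x_e$ for every edge inside $R$. Compute
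$$W=p_J^{-2}\sum_{e\subseteq R}w_e\bar x_e .$$
The algorithm returns the median of $W$ over $O(\log n)$ independent runs.

**Theorem 1** *Suppose that $\nu\le N$ and $1\le N\le n$. With high probability, Estimation Algorithm 1 returns a number within $\varepsilon N$ of $\nu_w$ and takes time $\tilde O((n+m)N^{-c})$. Here $c=(\varepsilon/2)^{O(1/\varepsilon^3)}$.*

Taking $N=n$ gives error $\varepsilon n$ in time $\tilde O((n+m)^{1-c/2})$ on every graph.

**Estimation Algorithm 2.** Start with $N=n$. Run Algorithm 1 with unit weights and accuracy $\varepsilon/8$. If its output is at least $N/4$, return that output. Otherwise halve $N$ and repeat. If $N$ falls below 1, return 0.

**Theorem 2** *With high probability, Estimation Algorithm 2 returns $\hat\nu$ with $|\hat\nu-\nu|\le\varepsilon\nu$ and takes time*
$$\tilde O\!\left(\frac{n+m}{(1+\nu)^{c}}\right),\qquad c=(\varepsilon/2)^{O(1/\varepsilon^3)} .$$
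*In particular, its time is $\tilde O(n+n^cm^{1-c})$, and hence $\tilde O(n^{2-c})$.*

The term $n$ in the last statement is necessary, because detecting a single edge takes $\Omega(n)$ queries. By [6], no positive $c$ works for all $\varepsilon$.

### 3.2 Dynamic Algorithm

Let $\eta=\varepsilon/20$. For every power of two $\beta\le2n$, each vertex keeps $\beta$ of its edges marked, or all of them if it has fewer. Let $G_\beta$ consist of the edges marked at both ends.

The algorithm holds an estimate $\hat\nu$, initially 0, and recomputes it after $1+\lfloor\eta\hat\nu\rfloor$ updates. To do so, it sets $N=2\hat\nu+1$ and takes the least power of two
$$\beta\ge\min\{n,\ C_0\min(\rho,2N)/\eta\},$$
where $C_0$ is the constant in **P4** below. It then runs Estimation Algorithm 2, with accuracy $\eta$ and fresh randomness, on the non-isolated vertices of $G_\beta$. If there are none, the new estimate is 0.

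**Theorem 3** *With high probability, this algorithm solves the Dynamic Problem with amortized update time $\tilde O(\rho^{1-c})$, where $c=c(\varepsilon)>0$.*

A graph with at most $m$ edges has arboricity $O(\sqrt m)$. Theorem 3 therefore includes an amortized bound of the form obtained in [10].

## 4 Preliminaries

### 4.1 Known Results

We use four published facts.

**P1** (Chernoff bound). Let $X$ be a sum of independent variables in $[0,1]$ with $\mathbb EX\le b$. For $0<\gamma\le1$,
$$\Pr(|X-\mathbb EX|\ge\gamma b)\le2e^{-\gamma^2b/3}.$$

**P2** (Edmonds [13]). Let $x\in\mathbb R_+^E$. Suppose that $x(v)\le1$ for every vertex $v$, and that $\sum_{e\subseteq U}x_e\le(|U|-1)/2$ for every vertex set $U$ of odd size. Then $x$ is a convex combination of matchings.

**P3** (Yoshida, Yamamoto and Ito [25]). Order the vertices of a graph $X$ uniformly at random, and let $I$ be the greedy maximal independent set. To test whether $v\in I$, recursively test the earlier neighbors of $v$ in increasing order, caching answers during the test. Answer no at the first neighbor found in $I$, and yes if there is none. The number of calls, averaged over the order and a uniform starting vertex, is at most $1+|E(X)|/|V(X)|$.

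**P4** (Solomon [24]). There is an absolute constant $C_0$ with the following property. Let a graph have arboricity at most $\rho$, and let $\beta\ge C_0\rho/\eta$. Let each vertex mark any $\beta$ of its edges, or all of them if it has fewer. Then the edges marked at both ends contain a matching of size at least $(1-\eta)\nu$.

### 4.2 A Local Oracle for Weighted Matching

An *operation* below is a request for the neighbor list of a vertex of $H$, with gains, or a computation taking time $\tilde O(1)$.

**Lemma 4** *There is an integer $\kappa=O(k^5)$ with the following property. Let $H$ have maximum degree at most $D$, where $D\ge k$, and matching number at most $N$. Let its edges have gains in $\{\delta,2\delta,\dots,1\}$, and let $\nu_g(H)$ be the maximum gain of a matching. A random seed defines a matching $M$ with*
$$\mathbb E\,g(M)\ge\nu_g(H)-2\delta N .$$
*The partner of any vertex in $M$, or its absence, is found in at most $D^\kappa$ operations. For an isolated vertex, only its own list is requested.*

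*Proof.* Start from the empty matching and run $40k^4$ phases.

An *improvement* of the current matching $M$ is a path or cycle $P$ with at most $9k$ edges such that $M\oplus P$ is a matching of larger gain. Each improvement adds at least $\delta$. Vertex-disjoint improvements can be applied simultaneously.

Choose $F=D^{O(k)}$ with $F\ge80k^3$ so that any $10k$ vertices meet at most $F/2$ paths and cycles with at most $9k$ edges. Let $X$ be the graph on the improvements in which two are adjacent when they share a vertex. Its maximum degree is at most $F$. It has at most $FN$ vertices, because every improvement meets a fixed vertex cover of size at most $2N$.

Give the improvements independent uniform ranks, and let $I$ be the greedy maximal independent set of $X$. Let $I'\subseteq I$ consist of the members whose test in **P3** finishes within $F^3$ calls. The phase applies all improvements in $I'$. By **P3** and Markov's inequality,
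$$\mathbb E|I\setminus I'|\le FN\cdot F/F^3=N/F. \tag{3}$$

We next bound $|I|$ from below. Let $M^*$ have maximum gain, and put $\phi=g(M^*)-g(M)$. Traverse each component of $M\oplus M^*$ and delete every $(2k)$th edge of $M^*$ encountered. The remaining matching $M'\subseteq M^*$ has lost gain at most $\delta N/2$.

Every component of $M\oplus M'$ has at most $4k$ edges of $M'$, and hence at most $9k$ edges. Switching on such a component gives a matching and increases the gain by at most $4k$. These changes sum to at least $\phi-\delta N/2$. So there are at least $(\phi-\delta N/2)/(4k)$ disjoint improvements.

Each of them meets a member of $I$, and a member of $I$ has at most $10k$ vertices. Therefore
$$|I|\ge\frac{\phi-\delta N/2}{40k^2}.$$
Together with (3) and $F\ge80k^3$, this shows that the gap $\phi'$ after the phase satisfies
$$\mathbb E[\phi'-\delta N\mid M]\le\Big(1-\frac1{40k^3}\Big)(\phi-\delta N).$$
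Initially $\phi\le N$. The final expected gap is thus at most $\delta N+e^{-k}N\le2\delta N$.

To find the partner of $v$ after a phase, enumerate the short paths and cycles through $v$. Partner queries for the previous phase identify the improvements among them. Run the truncated test on each improvement, enumerating neighbors in $X$ in the same way. This uses $D^{O(k)}$ operations and $D^{O(k)}$ partner queries for the previous phase. Over $40k^4$ phases, the total is $D^{O(k^5)}$.

The bits of the ranks are drawn on demand and stored, so all answers describe one matching. With high probability $O(k\log n)$ bits separate all ranks, and each comparison then takes time $\tilde O(1)$. $\square$

## 5 Accuracy and Running Time of the Estimation Algorithms

If (1) fails, then $N^c=\tilde O(1)$, and Theorem 1 follows from [12]. We therefore assume (1) and analyze one run.

### 5.1 Proof of Theorem 1: Accuracy

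The proof has three parts. We first show that the measured loads are accurate. We then show that bounded prices force $\bar x$ to be nearly feasible. Finally, we show that every schedule has nearly maximum gain, which forces $\bar x$ to be nearly optimal.

**Effect of preprocessing.** List the vertices by nonincreasing degree. We have $\delta N/B\ge B^{10}$. By **P1**, with high probability the $\lceil\delta N/(2B)\rceil$th sampled vertex has position between $\delta N/4$ and $\delta N$. In that case at most $\delta N$ vertices are made isolated, and
$$\Delta\le 8km/N. \tag{4}$$
Isolating these vertices and rounding the weights lowers $\nu_w$ by at most $2\delta N$.

Until the last paragraph of this subsection, $\nu_w$ refers to the preprocessed graph. Fix a vertex cover $C$ of that graph with $|C|\le2N$.

**Measured loads are accurate.** The following lemma is proved in Section 5.1.1.

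**Lemma 5** *With high probability, the following hold at the end of Step 1 of every epoch $j$.*

(a) *Every vertex satisfies $y^j(v)\le4$ and $|\hat\ell(v,a_v)-y^j(v)|\le\delta^2$.*

(b) *Every open copy, true or not, is adjacent to at most $2/\tau_j$ open true copies.*

Assume these conclusions from now on. Let $S_j$ be the set of closed vertices in epoch $j$. Summing loads over $C$ gives $|y^j|\le8N$. Every closed vertex has $y^j(v)\ge1-\delta^2$, and all loads sum to $2|y^j|$. It follows that
$$|S_j|\le3|y^j|\le24N,\qquad x^j(v)\le13k,\qquad |x^j|\le25kN. \tag{5}$$
Part (a) also gives $|\hat x_v-x^j(v)|\le3\delta$. By (2),
$$r_v(j)+\alpha\big(x^j(v)-1-6\delta\big)\ \le\ r_v(j+1)\ \le\ \big[r_v(j)+\alpha(x^j(v)-1)\big]_+ . \tag{6}$$

**Uniform bound on prices.**

**Lemma 6** *For every vertex $v$ and every $j\le J$,*
$$r_v(j)\le2,\qquad \sum_{i=0}^{j}\mathbf 1_{\{r_v(i)>0\}}\le\sum_{i<j}x^i(v). \tag{7}$$
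*Moreover, $\bar x(v)\le1+8\delta$ for every $v$, and*
$$|\bar x|\le3N,\qquad w\cdot\bar x\le\nu_w+10\delta N. \tag{8}$$

*Proof.* If $r_v(j)\ge1$, then $v$ has no profitable edge. Hence $x^j(v)=0$ and the price does not rise. Otherwise, (5) and (6) give $r_v(j+1)\le1+13k\alpha\le2$. This proves the first part of (7).

Next, (6) implies
$$r_v(i+1)-r_v(i)\le\alpha\big(x^i(v)-\mathbf 1_{\{r_v(i+1)>0\}}\big).$$
Summing over $i<j$, with $r_v(0)=0\le r_v(j)$, proves the second part.

Summing the left inequality in (6) gives
$$\bar x(v)\le1+6\delta+\frac{2}{\alpha J}=1+8\delta .$$
A sum over $C$ then gives $|\bar x|\le3N$.

It remains to check the odd sets. The vector $\bar x$ is an average of matchings plus a vector with entries at most $6k\max_j\tau_j\le\delta^4$. For odd $U$ with $3\le|U|\le k$, this gives
$$\sum_{e\subseteq U}\bar x_e\le\frac{|U|-1}2+\delta^2\le(1+8\delta)\frac{|U|-1}2 .$$
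For $|U|>k$, the load bound gives
$$\sum_{e\subseteq U}\bar x_e\le(1+8\delta)\frac{|U|}2\le\frac{1+8\delta}{1-\delta}\cdot\frac{|U|-1}2 .$$
Since $\delta\le1/100$, we have $(1+8\delta)/(1-\delta)\le1+10\delta$. By **P2**, $\bar x/(1+10\delta)$ is a convex combination of matchings. As $\nu_w\le N$, this proves (8). $\square$

**Few open vertices are unusable.** The next lemma is the reason for keeping counters at copies that are not true.

**Lemma 7** *In every epoch, $\sum_v|\Gamma_j(v)|\le k^7N/\tau_j$. Consequently, at most $\delta N$ open vertices are unusable.*

*Proof.* Let
$$Z=C\cup S_j\cup\{u:r_u(j)>0\}.$$
By (7) and (5), at most $2J\cdot25kN=50k^4N$ vertices have a positive price. Hence $|Z|\le51k^4N$.

We count the pairs $(v,u)$ with $u\in\Gamma_j(v)$. In every such pair, $v$ is open.

Suppose that $u\in Z$. The true copy of $v$ is adjacent to one of at most $k+1$ open copies of $u$. By Lemma 5(b), each such $u$ occurs in at most $2(k+1)/\tau_j$ pairs.

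Suppose that $u\notin Z$. Then $v\in C$, and the true copy of $u$ is $(u,0)$, which is open. Lowering a level preserves adjacency, so $(u,0)$ is adjacent to the open copy $(v,a_v)$. By Lemma 5(b), each $v\in C$ occurs in at most $2/\tau_j$ such pairs.

The total is at most $(102k^4(k+1)+4)N/\tau_j\le k^7N/\tau_j$. The second claim follows from $D_j=B/\tau_j$ and $B\ge k^8$. $\square$

**Each schedule has nearly maximum gain.** Let $\xi_j=\nu_g(H_j)-g(M_j)\ge0$, where $g$ is the gain vector of epoch $j$.

**Lemma 8** *In every epoch,*
$$\sum_v r_v(j)\big(x^j(v)-1\big)\le w\cdot x^j-\nu_w+3\delta N+\xi_j .$$

*Proof.* Write $r_v=r_v(j)$. Every edge satisfies $g_{uv}\ge w_{uv}-r_u-r_v-2\delta$. So the profitable edges of a maximum weight matching have total gain at least
$$\nu_w-\sum_vr_v-2\delta N .$$
By Lemma 7, all but $|S_j|+\delta N$ of these edges lie in $H_j$. Gains are at most 1, and therefore
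$$g(M_j)\ge\nu_w-\sum_vr_v-3\delta N-|S_j|-\xi_j .$$

The fractional part of the schedule pays for the closed vertices. It is supported on edges of gain at least $\delta$, so (5) gives
$$g\cdot(3k\,y^j)\ge3|y^j|\ge|S_j| .$$
Adding the last two inequalities,
$$g\cdot x^j\ge\nu_w-\sum_vr_v-3\delta N-\xi_j .$$

On a profitable edge both levels are below $k$, so $g_{uv}\le w_{uv}-r_u-r_v$. Hence $g\cdot x^j\le w\cdot x^j-\sum_vr_v\,x^j(v)$. The two bounds on $g\cdot x^j$ prove the lemma. $\square$

**Wrapping up: drift and sampling error.** The right inequality in (6) gives
$$r_v(j+1)^2\le r_v(j)^2+2\alpha\,r_v(j)\big(x^j(v)-1\big)+\alpha^2\Big(x^j(v)^2+\mathbf 1_{\{r_v(j)>0\}}\Big).$$
When $r_v(j)>0$, this uses $(x-1)^2\le x^2+1$ for $x\ge0$. When $r_v(j)=0$, it uses $[x-1]_+\le x$.

Sum over all $v$ and all $j<J$. By (5) and (7), the terms multiplying $\alpha^2$ add up to at most
$$(13k+1)\sum_{j<J}\sum_v x^j(v)\le28kJ|\bar x| .$$
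The squared prices telescope to a nonnegative number. Apply Lemma 8 and divide by $2\alpha J$. With $\bar\xi=\frac1J\sum_j\xi_j$, we obtain
$$w\cdot\bar x\ \ge\ \nu_w-3\delta N-\bar\xi-14\alpha k|\bar x|\ \ge\ \nu_w-45\delta N-\bar\xi. \tag{9}$$

The seed of $M_j$ is independent of $H_j$ and its gains, and the hypotheses of Lemma 4 hold for every outcome. Thus $\mathbb E\bar\xi\le2\delta N$ without any conditioning. By Markov's inequality, $\bar\xi\le20\delta N$ with probability at least $0.9$.

Given $\bar x$, the estimate $W$ has mean $w\cdot\bar x$. Disjoint edges fall inside $R$ independently. Using $\bar x(v)\le2$, $|\bar x|\le3N$ and $p_J\ge N^{-1/4}$, we get
$$\operatorname{Var}W\le p_J^{-2}\sum_e\bar x_e^2+p_J^{-1}\sum_v\bar x(v)^2\le6p_J^{-2}|\bar x|\le18N^{3/2}.$$
Since $N\ge B^{12}\ge k^{96}$, Chebyshev's inequality gives $|W-w\cdot\bar x|\le\delta N$ with probability at least $0.99$.

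Combine this with (8), (9) and the loss of $2\delta N$ in preprocessing. With probability at least $2/3$, $W$ is within $68\delta N\le\varepsilon N$ of the maximum weight in the original graph. By **P1**, the median of $O(\log n)$ runs has this accuracy with high probability.

#### 5.1.1 Proof of Lemma 5

Fix an epoch $j$, and condition on all samples and seeds that precede it. This fixes every level in epoch $j$, including those that the algorithm never evaluates.

For a copy $i$ that is open during round $t$, let $h_t(i)$ be the number of adjacent true copies that are open during that round. Define an ideal counter $\ell(i)$, which grows by $\theta_th_t(i)$ in each such round. At the end of Step 1, $\ell(v,a_v)=y^j(v)$.

Condition further on the rounds before $t$. The increment of $\hat\ell(i)$ is then a sum of independent variables in $[0,1/B]$, with mean $\theta_th_t(i)$. If this mean is at most 3, **P1** bounds the probability of an error above $\delta^2/(L+1)$ by
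$$2\exp\Big(-\frac{B\delta^4}{9(L+1)^2}\Big).$$
By (1) and a union bound, with high probability no such error occurs for any epoch, round and copy whose mean is at most 3. Assume this event.

We show by induction on $t$ that every mean is at most 3. It then follows that $|\hat\ell(i)-\ell(i)|\le\delta^2$ after every round.

For $t=0$, the mean is at most $\theta_0n\le1$. For $t\ge1$, a copy that is still open has $\hat\ell(i)<1$, and so $\ell(i)<1+\delta^2$. The set of open copies only shrinks. Hence
$$\theta_th_t(i)\le2\theta_{t-1}h_{t-1}(i)\le2\ell(i)\le2+2\delta^2\le3 .$$
This completes the induction. It also shows that $\ell(i)\le3+3\delta^2\le4$ at all times, which proves (a).

A copy that is open after round $L$ satisfies $\tau_jh_L(i)\le\ell(i)\le2$. This proves (b). $\square$

### 5.2 Proof of Theorem 1: Running Time

A *step* is either a computation taking time $\tilde O(1)$, or one scan of an adjacency list with $O(k)$ dictionary accesses per entry. Scanning the list of $v$ takes time $\tilde O(1+\min\{\deg v,\Delta\})$. Dictionaries are balanced search trees, so no array of length $n$ is initialized. Samples are generated by drawing the gaps between their members.

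**Evaluating one price.** Let $\mathrm{Eval}_j(v)$ return $r_v(0),\dots,r_v(j)$ and the partners of $v$ in $M_0,\dots,M_{j-1}$. The procedure $\mathrm{Eval}_0$ returns price zero. The procedure $\mathrm{Eval}_{j+1}(v)$ calls $\mathrm{Eval}_j(v)$, asks the oracle of Lemma 4 for the partner of $v$ in $M_j$, and applies (2).

When the oracle requests the list of a vertex $u$ in $H_j$, we proceed as follows.

- Call $\mathrm{Eval}_j(u)$, and scan the list of $u$ to obtain $\Gamma_j(u)$.
- If $u$ is not usable, return the empty list.
- Otherwise, call $\mathrm{Eval}_j(u')$ and scan the list of $u'$, for each of the at most $D_j$ vertices $u'\in\Gamma_j(u)$. This determines the gain of $uu'$ and whether $u'$ is usable.

Call $v$ *quiet at $j$* if $\Gamma_i(v)=\emptyset$ for all $i<j$.

**Lemma 9** *$\mathrm{Eval}_j(v)$ takes at most $K_j$ steps. If $v$ is quiet at $j$, it scans no list other than that of $v$. On the event of Lemma 5, at most $K_jN$ vertices are not quiet at $j$.*

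*Proof.* The step bound holds for $j=0$. If it holds for $j$, then $\mathrm{Eval}_{j+1}$ takes at most
$$K_j+D_j^\kappa(D_j+1)(K_j+2)+2\ \le\ K_j^{5\kappa+7}=K_{j+1}$$
steps, where we used $D_j\le K_j^5$.

If $\Gamma_i(v)=\emptyset$, then $v$ is isolated in $H_i$. The oracle requests only the list of $v$, and answering that request involves no other vertex. The second claim follows by induction.

By Lemma 7, at most $D_iN$ vertices have $\Gamma_i(v)\ne\emptyset$. Finally, $\sum_{i<j}D_i\le K_j$, because $K_{i+1}\ge K_i+D_i$. $\square$

**Cost of one sample.** Consider a $p_j$-sample, with $j\le J$. Let $T_v$ be the upper bound supplied by Lemma 9 on the time to evaluate $v$ and then scan its list. Thus
$$T_v=\tilde O\big(K_j(1+\min\{\deg v,\Delta\})\big)\ \text{ if $v$ is quiet},\qquad T_v=\tilde O\big(K_j(1+\Delta)\big)\ \text{ otherwise}.$$
These bounds are determined before the sample is drawn. By (4) and $N\le n$,
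$$\sum_vT_v=\tilde O\Big(K_j(n+m)+K_j^2N(1+\Delta)\Big)=\tilde O\big(K_j^2(n+m)\big).$$
Since $p_j=K_j^{-3}$ and $K_j\ge B$, the sum of $T_v$ over the sample has mean $\tilde O((n+m)/B)$.

Each single $T_v$ is $\tilde O(K_j(n+m)/N)$. This is also $\tilde O((n+m)/B)$, because $K_jB\le N$. By **P1**, the sample is processed in time $\tilde O((n+m)/B)$ with high probability.

**Wrapping up.** A run uses $J(L+1)+1$ such samples, and preprocessing takes time $\tilde O(n/B)$ with high probability. There are $O(\log n)$ runs, and $B\ge N^c/2$. Finally, $A^J=k^{O(k^3)}$ gives the stated value of $c$. This completes the proof of Theorem 1. $\square$

### 5.3 Proof of Theorem 2: Multiplicative Error

Algorithm 2 makes $O(\log n)$ calls to Algorithm 1. With high probability, every call with $N\ge\nu$ meets the guarantees of Theorem 1. Assume this event.

The inequality $N\ge\nu$ holds initially. If a call returns less than $N/4$, then $\nu<N/4+N/8<N/2$, so the inequality survives the halving. In particular, $N<1$ is reached only when $\nu=0$.

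If a call returns at least $N/4$, then $\nu\ge N/8$. Its error is at most $\varepsilon N/8\le\varepsilon\nu$.

Every call has $N\ge\max\{1,\nu\}$, which gives the time bound. The last assertion of the theorem follows from $\nu\ge m/(2n)$ and $m\le n^2$. $\square$

## 6 Update Time of the Dynamic Algorithm

The proofs in Section 5 remain valid if $\log n$ is replaced throughout by the logarithm of any larger number. The failure probability is then polynomially small in that number. When we run Algorithm 2 on a subgraph, we use the logarithm of the original $n$. Each recomputation has fresh randomness, so with high probability all of them succeed, even when updates depend on earlier outputs.

### 6.1 Proof of Theorem 3

**Accuracy.** We show by induction that, just after a recomputation,
$$(1-2\eta)\nu\le\hat\nu\le(1+\eta)\nu. \tag{10}$$
This holds for the empty graph. An update changes the matching number by at most one. So the matching number $\nu'$ at the next recomputation satisfies
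$$\nu'\le2\hat\nu+1=N,\qquad 1+\nu'\ge\max\{1,\hat\nu/2\}\ge N/5. \tag{11}$$
The stars centered on a vertex cover contain all edges. Hence the arboricity is at most $\min(\rho,2N)$.

If $\beta\ge n$, then $G_\beta$ is the whole graph. Otherwise **P4** applies. In both cases $G_\beta$ has matching number between $(1-\eta)\nu'$ and $\nu'$, and Theorem 2 restores (10).

Between recomputations, the matching number moves by at most $\eta\hat\nu\le2\eta\nu$. The relative error is therefore always at most $4\eta/(1-2\eta)\le\varepsilon$.

**Update time.** For each $\beta$, an insertion marks the new edge at each end that has room. A deletion requires at most one replacement mark at each end. Thus $G_\beta$ changes by $O(1)$ edges. The adjacency arrays and a numbering of the non-isolated vertices, for all the graphs $G_\beta$, can be maintained in amortized time $\tilde O(1)$.

At a recomputation, $G_\beta$ has maximum degree at most $\beta$ and a vertex cover of size at most $2N$. It therefore has $O(N\beta)$ edges and non-isolated vertices. By Theorem 2 and (11), the recomputation takes time $\tilde O(\beta N^{1-c})$.

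Charge this time to the preceding $1+\lfloor\eta\hat\nu\rfloor=\Omega(\eta N)$ updates. Since $\beta=O(\min(\rho,N)/\eta)$, the charge per update is
$$\tilde O\big(\min(\rho,N)\,N^{-c}\big)\le\tilde O(\rho^{1-c}).$$
This completes the proof of Theorem 3. $\square$

## 7 Conclusion

Backlog-based prices, driven by sampled loads, give a $1\pm\varepsilon$ estimate of the matching number from adjacency lists in time $\tilde O((n+m)/(1+\nu)^c)$. Together with the lower bound of [6], this shows that a polynomial saving over quadratic time is available for every fixed $\varepsilon$, and that the saving must vanish as $\varepsilon\to0$.

The exponent obtained here is very small, and we have not determined its best dependence on $\varepsilon$. The algorithms estimate the size of a matching and do not list its edges. In particular, Theorem 3 makes no claim about maintaining the matching itself.

## References

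[1] K. J. Ahn and S. Guha. Linear programming in the semi-streaming model with application to the maximum matching problem. *Information and Computation*, 2013.

[2] A. Azarmehr, S. Behnezhad, M. Roghani and A. Rubinstein. Tight pair query lower bounds for matching and earth mover's distance. *FOCS*, 2025.

[3] S. Behnezhad. Time-optimal sublinear algorithms for matching and vertex cover. *FOCS*, 2021.

[4] S. Behnezhad, M. Derakhshan and M. Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. *STOC*, 2020.

[5] S. Behnezhad, M. Roghani and A. Rubinstein. Sublinear time algorithms and complexity of approximate maximum matching. *STOC*, 2023.

[6] S. Behnezhad, M. Roghani and A. Rubinstein. Approximating maximum matching requires almost quadratic time. *STOC*, 2024.

[7] S. Behnezhad, M. Roghani, A. Rubinstein and A. Saberi. Beating greedy matching in sublinear time. *SODA*, 2023.

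[8] L. Beretta and A. Rubinstein. Approximate earth mover's distance in truly-subquadratic time. *STOC*, 2024.

[9] S. Bhattacharya, P. Kiss and T. Saranurak. Sublinear algorithms for $(1.5+\varepsilon)$-approximate matching. *STOC*, 2023.

[10] S. Bhattacharya, P. Kiss and T. Saranurak. Dynamic $(1+\varepsilon)$-approximate matching size in truly sublinear update time. *FOCS*, 2023.

[11] E. Cohen and M. Roghani. Optimal LCA and sublinear estimation for bipartite matching in $\Delta^{O(1/\varepsilon)}$ queries. arXiv:2611.06024, 2026.

[12] R. Duan and S. Pettie. Linear-time approximation for maximum weight matching. *Journal of the ACM*, 2014.

[13] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *Journal of Research of the National Bureau of Standards B*, 1965.

[14] M. Ghaffari, T. Gouleakis, C. Konrad, S. Mitrović and R. Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. *PODC*, 2018.

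[15] M. Gupta and R. Peng. Fully dynamic $(1+\varepsilon)$-approximate matchings. *FOCS*, 2013.

[16] L. Jiang, D. Shah, J. Shin and J. Walrand. Distributed random access algorithm: scheduling and congestion control. arXiv, 2009; *IEEE Transactions on Information Theory*, 2010.

[17] L. Jiang and J. Walrand. A distributed CSMA algorithm for throughput and utility maximization in wireless networks. *IEEE/ACM Transactions on Networking*, 2010.

[18] M. Kapralov, S. Mitrović, A. Norouzi-Fard and J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. *SODA*, 2020.

[19] S. Mahabadi, M. Roghani and J. Tarnawski. A 0.51-approximation of maximum matching in sublinear $n^{1.5}$ time. *ICALP*, 2025.

[20] H. N. Nguyen and K. Onak. Constant-time approximation algorithms via local improvements. *FOCS*, 2008.

[21] M. Parnas and D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. *Theoretical Computer Science*, 2007.

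[22] D. Peleg and S. Solomon. Dynamic $(1+\varepsilon)$-approximate matchings: a density-sensitive approach. *SODA*, 2016.

[23] S. Plotkin, D. Shmoys and É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Mathematics of Operations Research*, 1995.

[24] S. Solomon. Local algorithms for bounded degree sparsifiers in sparse graphs. *ITCS*, 2018.

[25] Y. Yoshida, M. Yamamoto and H. Ito. Improved constant-time approximation algorithms for maximum matchings and other optimization problems. *SIAM Journal on Computing*, 2012.
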